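# The number of simplicial spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalai's generalization of Cayley's formula counts each $d$-dimensional hypertree with weight equal to the squared order of its torsion. We determine the unweighted count up to a subexponential factor. Over every field, the number of hypertrees on $n$ vertices is $((\kappa_d+o(1))n)^{\binom{n-1}{d}}$ for an explicit constant $\kappa_d$. The same constant governs every regular complex of large degree. We also prove the Linial–Peled conjecture that almost no hypertree is collapsible. Finally, we prove the Łuczak–Peled conjecture on torsion in random complexes below the critical density, and disprove it above that density.

## 1. Introduction

Fix $d\ge2$. In a pure $d$-dimensional simplicial complex $\Delta$, the $d$-faces are *facets* and the $(d-1)$-faces are *ridges*. A *spanning tree over a field* $\mathbb F$ is a set of facets whose columns form a basis of the column space of the boundary matrix $\partial_d$ over $\mathbb F$. Let $t_{\mathbb F}(\Delta)$ be the number of spanning trees. The spanning trees of the complete $d$-complex $K_n^d$ on $n$ vertices are called *hypertrees*. Each has $\binom{n-1}d$ facets.

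### Previous results

Kalai [11] proved that the rational hypertrees satisfy
$$\sum_T |H_{d-1}(T;\mathbb Z)|^2=n^{\binom{n-2}d}.$$
Similar formulas are known for complete colorful complexes [1], shifted complexes [7] and color-shifted complexes [8]. All of them carry the torsion weight. Recent work on random hypertrees, such as [10, 17, 18], also concerns the torsion-weighted measure.

The unweighted count has been open since Kalai's paper; see [12, 14]. Write $t_{\mathbb Q}(K_n^d)=(a_n n)^{\binom{n-1}d}$. Kalai showed that $1/(d+1)<a_n<e/(d+1)$. The best previous bounds are due to Linial and Peled [14]. For $d=2$ their lower bound is about $0.751$, and their upper bound is slightly below $e/3\approx0.906$.

### New results

Let $\lambda=\lambda_d>0$ be the unique solution of
$$\frac1\lambda-\frac1{e^\lambda-1}=\frac1{d+1},\qquad\text{and put}\qquad \kappa_d=e^{\lambda/(d+1)}\,\frac{1-e^{-\lambda}}{\lambda}.\tag{1}$$
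Numerically, $\kappa_2\approx0.841$, $\kappa_3\approx0.665$ and $\kappa_4\approx0.540$.

**Theorem 1.** *For every $d\ge2$, uniformly over all fields $\mathbb F$,*
$$t_{\mathbb F}(K_n^d)=\big((\kappa_d+o(1))\,n\big)^{\binom{n-1}d}.$$

By Kalai's formula, the mean of $|H_{d-1}(T;\mathbb Z)|^2$ over all rational hypertrees is therefore $(1/\kappa_d+o(1))^{\binom{n-1}d}$.

Theorem 1 is a case of a general law. Let $R$ be the set of ridges of $\Delta$, and define the Minkowski sum
$$P_\Delta=\sum_{\sigma\text{ a facet}}\operatorname{conv}\big(\{0\}\cup\{\mathbf e_\tau:\tau\text{ a ridge of }\sigma\}\big)\subset\mathbb R^R .$$

**Theorem 2.** *Fix $d\geq 2$ and $C\ge1$. Suppose $\Delta$ has $N$ ridges, each lying in at least $D$ and at most $CD$ facets. As $D\to\infty$, the following hold uniformly in $\Delta$ and $\mathbb F$.*

*(a) $t_{\mathbb F}(\Delta)=e^{o(N)}\operatorname{Vol}(P_\Delta)$.*

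*(b) If every ridge lies in exactly $D$ facets, then $t_{\mathbb F}(\Delta)=((\kappa_d+o(1))D)^N$.*

Theorem 1 follows by taking $N=\binom nd$ and $D=n-d$, since $\big(N-\binom{n-1}d\big)\log n=o(N)$. Part (b) is the higher-dimensional analogue of Alon's theorem on regular graphs [2]. It covers complete colorful complexes with equal color classes. Part (a) covers the uniform blow-ups of any fixed pure complex, for example a color-shifted one.

A set of facets is *$d$-collapsible* if it can be emptied by repeatedly deleting a facet having a ridge that lies in no other remaining facet. Linial and Peled [14] conjectured that almost no hypertree is $d$-collapsible, and asked whether the proportion is $e^{-\Omega(n^d)}$. We prove a stronger statement.

**Theorem 3.** *For every $d\ge2$ there is $\varepsilon>0$ such that, for large $n$ and every field, all but an $e^{-\varepsilon n^d}$ fraction of the hypertrees cannot be made $d$-collapsible by deleting at most $\varepsilon n^d$ facets.*

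The Linial–Meshulam complex $Y_d(n,c/n)$ has a full $(d-1)$-skeleton and contains each facet independently with probability $c/n$. Linial and Peled [13] computed its real Betti numbers and located its phase transition at $c_d^*=\lambda/(1-e^{-\lambda})^d$. Łuczak and Peled [15] conjectured that its homology is asymptotically almost surely (a.a.s.) torsion-free whenever $c$ is bounded away from $c_d^*$.

**Theorem 4.** *Let $d\ge2$ and $Y=Y_d(n,c/n)$.*

*(a) For fixed $c$, a.a.s. the Betti numbers of $Y$ over all fields agree up to $o(n^d)$.*

*(b) If $c=c(n)$ satisfies $\limsup c<c_d^*$, then a.a.s. $H_{d-1}(Y;\mathbb Z)$ is torsion-free, and over every field $H_d(Y)$ is spanned by boundaries of $(d+1)$-simplices.*

*(c) For fixed $c>c_d^*$, the probability that $H_{d-1}(Y;\mathbb Z)$ has $2$-torsion is bounded away from zero as $n\to\infty$.*

### Method

The volume of $P_\Delta$ counts families of facets that can be matched to distinct ridges. Section 3 shows that, over any field, the rank of a random family is close to its matching number, with superexponentially small failure probability. This bound survives conditioning on the exponentially rare event that a perfect matching exists, which gives Theorem 2(a). The other results follow from this bound and from the geometry of $P_\Delta$.

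## 2. Notation

Put $k=d+1$. Let $E$ be the set of facets, and let $M=|E|$ and $N=|R|$. We regard a facet both as a column of $\partial_d$ and as the set of its $k$ ridges, which is the support of that column. For $S\subseteq R$, let $f(S)$ be the number of facets all of whose ridges lie in $S$. For $x\in\mathbb R^R$, put $x(S)=\sum_{\tau\in S}x_\tau$.

In Sections 3–5, the only further property of simplicial complexes that we use is:

> Two distinct ridges lie in at most one common facet.

Under the hypotheses of Theorem 2 we thus have $N>D$ and $ND/k\le M\le CND/k$.

Write $P=P_\Delta$ and $V=\operatorname{Vol}(P)$. If $0\le y\le x$ and $x\in P$, then $y\in P$. Since $P$ contains $\sum_\sigma\frac1k\mathbf 1_\sigma$,
$$[0,D/k]^R\subseteq P.\tag2$$

The *matching number* $\nu$ of a sequence of facets is the largest number of its terms that can be assigned distinct ridges, each lying in its term. The rank $\operatorname{rk}$ of the sequence over any field is at most $\nu$, as one sees by expanding a nonzero minor. We use Postnikov's volume formula [19, §9] in the form
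$$N!\,V=\#\{(\sigma_1,\dots,\sigma_N)\in E^N:\ \nu=N\}.\tag3$$
This is the expansion of $V$ in mixed volumes. The mixed volume of $N$ of the simplices defining $P$ is $1/N!$ if $\nu=N$, and zero otherwise.

## 3. Rank and matching number

Fix a field $\mathbb F$ and a real number $L\ge1$. Given a subspace $U\subseteq\mathbb F^R$, call a ridge *heavy* if it lies in at least $L$ facets whose columns belong to $U$. Heavy ridges play the role of the frozen variables in [5]. The next proof is a random-ordering argument of Caro–Wei type.

**Lemma 5.** *There are at most $\dim U+L^{-1/d}N$ heavy ridges.*

*Proof.* Give the ridges independent uniform labels in $[0,1]$. Call a ridge *leading* if it has the largest label in some facet whose column belongs to $U$. Choosing one such facet for each leading ridge gives a triangular system. So there are at most $\dim U$ leading ridges.

The facets through a given ridge are otherwise disjoint. A heavy ridge therefore fails to be leading with probability at most
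$$\int_0^1(1-t^d)^L\,dt\le\int_0^\infty e^{-Lt^d}dt=\Gamma(1+1/d)L^{-1/d}\le L^{-1/d}.$$
Take expectations. ∎

**Proposition 6.** *Let $0<\varepsilon\le1$ and $M/N\ge(3/\varepsilon)^{2d}$. If $\sigma_1,\dots,\sigma_m$ are independent uniformly random facets, then over any field*
$$\Pr(\nu-\operatorname{rk}\ge\varepsilon N)\le(10/\varepsilon)^m\,(N/M)^{\varepsilon N/6}.$$

*Proof.* Put $L=\sqrt{M/N}$ and $h=\lceil3/\varepsilon\rceil$, so that $L^{-1/d}\le\varepsilon/3$. Starting with $I_0=\{1,\dots,m\}$, define
$$U_i=\operatorname{span}\{\sigma_a:a\in I_i\},\qquad S_i=\{\text{ridges heavy for }U_i\},\qquad I_{i+1}=\{a\in I_i:\sigma_a\subseteq S_i\}.$$
The numbers $r_i=\dim U_i$ are nonincreasing and lie in $[0,N]$. Hence $r_t-r_{t+1}\le\varepsilon N/3$ for some $0\le t<h$.

By successively extending bases, choose $B\subseteq I_0$ such that $B\cap I_i$ indexes a basis of $U_i$ for every $i\le t+1$. Let $J=I_0\setminus(I_{t+1}\cup B)$. The terms indexed by $I_{t+1}$ can be matched only into $S_t$, so Lemma 5 gives
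$$\nu\le|S_t|+|I_0\setminus I_{t+1}|\le \Big(r_t+\frac{\varepsilon N}3\Big)+(r_0-r_{t+1})+|J|\le \operatorname{rk}+\frac{2\varepsilon N}3+|J|.$$
Thus $\nu-\operatorname{rk}\ge\varepsilon N$ implies $|J|\ge\varepsilon N/3$.

Define the *level* of $a\in B\cup J$ to be the largest $i\le t+1$ with $a\in I_i$. Record $B$, $J$ and the levels of their elements. There are at most $(2h+2)^m\le(10/\varepsilon)^m$ possible records.

Fix a record with $|J|\ge\varepsilon N/3$, and expose $\sigma_a$ for all $a\notin J$. If the record occurs, then $U_i$ is the span of the terms in $B$ of level at least $i$, and this span is already determined. For each $a\in J$ of level $i$, the facet $\sigma_a$ must belong to this span and contain a ridge that is not heavy for it. At most $LN$ facets do so. The record therefore has probability at most
$$(LN/M)^{|J|}\le(N/M)^{\varepsilon N/6}.$$
Sum over the records. ∎

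## 4. Proof of Theorem 2(a)

**Upper bound.** Let $\partial_d$ have rank $N-s$, and fix a set $R'$ of $N-s$ rows spanning its row space. Every spanning tree has a nonzero minor on $R'$, so it can be matched onto $R'$.

Choose a spanning tree. For each ridge outside $R'$, choose an extra facet containing it. Then list these $N$ items in any order. There are at least $t_{\mathbb F}(\Delta)D^sN!$ ways to do this, and each gives a sequence with $\nu=N$. The choices can be recovered from the sequence, the positions of the extra terms, and their assigned ridges. So each sequence arises at most $\binom Nsk^s$ times. By (3),
$$t_{\mathbb F}(\Delta)\le\binom Ns(k/D)^s\,V\le(1+k/D)^NV.$$

**Lower bound.** Fix a small $\varepsilon>0$ and let $D$ be large. By (2) and (3), a uniformly random sequence in $E^N$ has $\nu=N$ with probability
$$N!\,V/M^N\ge(eC)^{-N}.$$
By Proposition 6, it has $\nu-\operatorname{rk}\ge\varepsilon N$ with probability at most $\frac12(eC)^{-N}$. So at least $N!\,V/2$ sequences have rank at least $N-s$, where now $s=\lceil\varepsilon N\rceil$.

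Let $A_i$ be the number of linearly independent sequences of $i$ facets. We have shown that
$$A_{N-s}\binom NsM^s\ge N!\,V/2.$$

Put $u=\lceil(D/2)^{-1/d}N\rceil$. Then $u\le s$ and $u\log D=o(N)$. Apply Lemma 5 with $L=D/2$ to the span of an independent sequence of length $i<N-u$. At least $N-u-i$ ridges are not heavy, and each of them lies in at least $D/2$ facets outside the span. Hence the sequence has at least $(N-u-i)D/(2k)$ independent extensions by one facet. It follows that
$$A_{N-u}\ge A_{N-s}\,(s-u)!\,(D/2k)^{s-u}.$$

Every independent sequence lies in a spanning tree, and a tree contains at most $N!/u!$ independent sequences of length $N-u$. We combine these estimates with $u!(s-u)!\ge(s/2e)^s$, $\binom Ns\le(eN/s)^s$ and $M\le CND/k$:
$$t_{\mathbb F}(\Delta)\ge\frac V2\cdot\frac{u!\,(s-u)!\,(D/2k)^{s-u}}{\binom NsM^s}\ge\frac V2\Big(\frac{\varepsilon^2}{4e^2C}\Big)^sD^{-u}.$$
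Take $N$th roots, let $D\to\infty$, and then let $\varepsilon\to0$. ∎

## 5. Proof of Theorem 2(b)

Now every ridge lies in exactly $D$ facets, so $M=ND/k$. Write $\kappa=\kappa_d$. We must show that $V=(\kappa D)^Ne^{o(N)}$.

### The upper bound

The density $\lambda e^{-\lambda z}/(1-e^{-\lambda})$ on $[0,1]$ has mean $1/\lambda-1/(e^\lambda-1)$. This mean decreases strictly from $1/2$ to $0$ as $\lambda$ ranges over $(0,\infty)$, so (1) has a unique solution. For that solution the mean is $1/k$. The quantile function of this density is
$$q(t)=-\lambda^{-1}\log\big(1-(1-e^{-\lambda})t\big).$$

Let $(\xi_\tau)_{\tau\in R}$ be independent and uniform on $[0,1]$, and put $x_\tau=Dq(\xi_\tau)$. Then $\mathbb E\,x(R)=M$, and the law $\mu$ of $x$ has density
$$(\kappa D)^{-N}\exp\big(\lambda(M-x(R))/D\big)\qquad\text{on }[0,D]^R.\tag4$$
Every point of $P$ lies in $[0,D]^R$ and has coordinate sum at most $M$. Since $\mu(P)\le1$, we get $V\le(\kappa D)^N$.

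### A typical point nearly satisfies all the constraints

**Lemma 7.** *The function $G(u)=\int_0^u(q(t)-t^d)\,dt$ is positive on $(0,1)$ and vanishes at $0$ and $1$.*

*Proof.* Both $q$ and $t^d$ have integral $1/k$, so $G(1)=0$. We have $q(t)/t^d=\sum_{j\ge1}c_jt^{j-d}$ with all $c_j>0$. Since $d\ge2$, this ratio is strictly convex on $(0,1]$ and tends to infinity at $0$. It equals $1$ at $t=1$, and hence at no more than one other point. So $q(t)-t^d$ changes sign exactly once, from positive to negative. ∎

Lemma 7 is the feasibility condition in Border's theorem on auctions [4]. The next lemma is a finite version of that theorem, with a margin that we need in Section 6. Put $g(S)=|S|D/k-f(S)$. Counting incidences shows that $g(S)\geq0$.

**Lemma 8.** *For each $\gamma\in(0,1)$ there are a constant $\theta=\theta(d,\gamma)\in(0,1)$ and a random variable $W\ge0$ with $\mathbb EW=o(ND)$ such that, almost surely,*
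$$x(S)-f(S)\ge\theta\big(g(S)-\gamma ND\big)-W\qquad\text{for all }S\subseteq R.$$

*Proof.* By Lemma 7 and compactness, we can choose $\theta\in(0,1)$ so that
$$G_\theta(u):=G(u)-\theta(u-u^k)/k\ge-\theta\gamma\qquad(0\le u\le1).$$

Divide $[0,1]$ into $K$ equal intervals. Let $q_j$ and $b_j$ be the averages of $q(t)$ and $t^d$ on the $j$th interval. Let $R_j$ be the set of ridges whose label $\xi_\tau$ lies in that interval.

A permutation $\pi$ of the intervals acts on $[0,1]$ by translations and preserves Lebesgue measure. Assign each facet to its ridge with the largest value of $\pi(\xi_\tau)$, and let $y^\pi_\tau$ be the number of facets assigned to $\tau$. Then $f(S)\le y^\pi(S)$ for every $S$. The facets through $\tau$ are otherwise disjoint, so given $\xi_\tau$, the variable $y_\tau^\pi$ is binomial with parameters $D$ and $\pi(\xi_\tau)^d$.

Define
$$W_1=\sum_j\sum_{\tau\in R_j}|x_\tau-Dq_j|,\qquad W_2=\frac{dND}K+\sum_{\pi,\tau}\big|y^\pi_\tau-D\pi(\xi_\tau)^d\big|,\qquad W_3=D\sum_j\big|K|R_j|-N\big|,$$
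and $W=W_1+W_2+W_3$. Since $q$ increases from $0$ to $1$, we have $\mathbb EW_1\le ND/K$. Bounding the other terms by standard deviations gives
$$\frac{\mathbb EW}{ND}\le\frac{d+1}K+\frac{K!}{\sqrt D}+\frac{K^{3/2}}{\sqrt N}.$$
This is $o(1)$ if $K\to\infty$ slowly enough with $D$.

Given $S$, let $n_1\ge\dots\ge n_K$ be the numbers $|S\cap R_j|$ in decreasing order. The $q_j$ increase, so the rearrangement inequality gives
$$x(S)\ge D\sum_jq_jn_j-W_1.$$
Taking $\pi$ to be the permutation that performs this sorting gives
$$f(S)\le y^\pi(S)\le D\sum_jb_jn_j+W_2.$$
Therefore
$$x(S)-f(S)-\theta g(S)\ge D\sum_j\big(q_j-(1-\theta)b_j-\theta/k\big)n_j-W_1-W_2.$$
The first $j$ coefficients in this sum add up to $KG_\theta(j/K)$, and $G_\theta(1)=0$. By summation by parts, the first term on the right equals
$$DK\sum_{j<K}G_\theta(j/K)(n_j-n_{j+1})\ge-\theta\gamma DKn_1\ge-\theta\gamma ND-W_3.$$
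This proves the lemma. ∎

### The lower bound

Consider a network with an arc of capacity $x_\tau$ from the source to each ridge $\tau$, arcs of infinite capacity from each ridge to the facets containing it, and an arc of capacity $1$ from each facet to the sink. Its minimum cut is $\min_S\big(x(S)+M-f(S)\big)$. A maximum flow therefore gives a point $y\in P$ with $y\le x$ and
$$x(R)-y(R)=x(R)-M+\max_S\big(f(S)-x(S)\big).$$
This quantity is nonnegative. By Lemma 8, its expectation is at most $\gamma ND+o(ND)$ for every $\gamma>0$, and hence is $o(ND)$.

Fix $\varepsilon>0$. Let $\mathcal G$ be the set of $x\in[0,D]^R$ with
$$x(R)-y(R)\le\varepsilon^2M\qquad\text{and}\qquad x(R)\ge M-\varepsilon ND.$$
The inequalities of Markov and Chebyshev give $\mu(\mathcal G)\ge1/2$ for large $D$. By (4),
$$\operatorname{Vol}(\mathcal G)\ge\tfrac12(\kappa D)^Ne^{-\lambda\varepsilon N}.$$

For $x\in\mathcal G$, round $x-y$ down to a point $(\varepsilon D/k)a$ with $a\in\mathbb Z_{\ge0}^R$. Then $a(R)\le\varepsilon N$, and the rounding error lies in $\varepsilon P$ by (2). So $\mathcal G$ is covered by $\binom{N+\lfloor\varepsilon N\rfloor}N$ translates of $(1+\varepsilon)P$, and
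$$\binom{N+\lfloor\varepsilon N\rfloor}N(1+\varepsilon)^N\,V\ge\tfrac12(\kappa D)^Ne^{-\lambda\varepsilon N}.$$
Letting $D\to\infty$ and then $\varepsilon\to0$ gives $V\geq(\kappa D)^Ne^{-o(N)}$. This completes the proofs of Theorems 2 and 1. ∎

## 6. Proof of Theorem 3

Let $\Delta=K_n^d$. We encode collapsible sets as disjoint boxes inside a region of exponentially small $\mu$-measure.

**The region.** Let $|S|=\lfloor N/2\rfloor$. The Kruskal–Katona theorem gives $f(S)\le(2^{-1-1/d}+o(1))M$, while $|S|D/k=(\frac12+o(1))M$. So $g(S)\ge2\gamma ND$ for some $\gamma=\gamma(d)>0$. Put
$$\Phi(x)=\min_{|S|=\lfloor N/2\rfloor}\big(x(S)-f(S)\big).$$
By Lemma 8, there is $\alpha=\alpha(d)\in(0,1/4)$ with $\mathbb E\Phi\ge3\alpha ND$ for large $n$. Changing one coordinate of $x$ changes $\Phi$ by at most $D$. McDiarmid's bounded differences inequality gives
$$\mu(\Phi\le2\alpha ND)\le e^{-2\alpha^2N}.\tag5$$

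**The encoding.** Fix $0<\eta\le\alpha$ and put $s=\lceil\eta N\rceil$. Let $X$ be a $d$-collapsible set of $N-s$ facets. Fix a collapse of $X$. It pairs the facets of $X$ with distinct ridges. Let $Z$ be the set of the $s$ unpaired ridges, and order the paired ridges in reverse order of removal. The facet paired with $\tau$ then consists of $\tau$, ridges of $Z$, and ridges earlier than $\tau$.

Run the following version of Dhar's burning algorithm [6], using a fixed order on $E$. Initially the burnt ridges are those of $Z$.

> While some unexamined facet has exactly one unburnt ridge, take the first such facet $\sigma$, with unburnt ridge $\tau$. Declare $\sigma$ *examined at* $\tau$. If $\sigma\in X$, burn $\tau$.

Every ridge burns. Otherwise, let $\tau$ be the earliest ridge that is unburnt at the end. Its partner in $X$ has no other unburnt ridge, so that facet was examined at $\tau$ and burnt it, a contradiction. Since $N-s$ ridges burn during the process, the facets that cause burning are exactly those of $X$.

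For $\tau\notin Z$, let $j_\tau\in\{1,\dots,D\}$ be the number of facets examined at $\tau$. The pair $(Z,j)$ determines $X$: rerun the process, burning $\tau$ at its $j_\tau$th examination.

Let $S$ be the burnt set at any moment. The facets examined at ridges of $S\setminus Z$ are distinct and have all their ridges in $S$. Hence $\sum_{\tau\in S\setminus Z}j_\tau\le f(S)$. Apply this when $|S|=\lfloor N/2\rfloor$ and when $S=R$. It shows that every point $x$ of the box
$$[0,D]^Z\times\prod_{\tau\notin Z}(j_\tau-1,j_\tau]$$
satisfies $\Phi(x)\le sD\le2\alpha ND$ and $x(R)\le M+sD$.

**The count.** By (4), each box has $\mu$-measure at least $D^s(\kappa D)^{-N}e^{-\lambda s}$. For fixed $Z$ the boxes are disjoint. By (5), the number of sets $X$ is at most
$$\binom Ns(\kappa D)^ND^{-s}e^{\lambda s}e^{-2\alpha^2N}.$$
Each $X$ lies in at most $\binom Ms\le(eD/\eta)^s$ hypertrees. So the number of hypertrees containing some such $X$ is at most
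$$(\kappa D)^N\big(e^{\lambda+2}/\eta^2\big)^se^{-2\alpha^2N}\le(\kappa D)^Ne^{-\alpha^2N},$$
provided $\eta$ is small enough. By Theorem 2(b), this is at most an $e^{-\alpha^2N/2}$ fraction of all hypertrees for large $n$.

A hypertree has $N-o(N)$ facets, and subsets of $d$-collapsible sets are $d$-collapsible. So a hypertree that becomes $d$-collapsible after at most $\eta N/2$ deletions contains such an $X$. Since $N=\Theta(n^d)$, the theorem follows. ∎

## 7. Proof of Theorem 4

We continue to work in $K_n^d$. Let $\operatorname{cl}(Y)$ be the set of facets whose columns lie in the rational span of the columns of $Y$. A *core* is a nonempty set of facets covering no ridge exactly once. We use three published facts about $Y=Y_d(n,c/n)$ with $c$ fixed.

- **(F1)** [13] If $c<c_d^*$, then a.a.s. $H_d(Y;\mathbb Q)$ is spanned by the boundaries of $(d+1)$-simplices that are contained in $Y$.
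- **(F2)** [13] If $c>c_d^*$, then $\mathbb E|\operatorname{cl}(Y)|/M$ tends to a positive limit.
- **(F3)** [3, Theorem 4.1] There is $\delta=\delta(c,d)>0$ such that a.a.s. every core in $Y$ with at most $\delta n^d$ facets contains the boundary of a $(d+1)$-simplex.

The torsion of $H_{d-1}(Y;\mathbb Z)$ is the torsion of the cokernel of the boundary matrix of $Y$. Its order divides a nonzero minor, so it is at most $k^{N/2}$ by Hadamard's inequality. A prime $p$ divides this order exactly when the rank over $\mathbb F_p$ is smaller than the rank over $\mathbb Q$. As in [9, 15], this limits the primes that we need to consider.

### Part (a)

Fix $\varepsilon>0$. A given set of $m$ facets equals $Y$ with probability at most $(c/n)^m$, and it corresponds to $m!$ sequences. Also $\operatorname{rk}_{\mathbb Q}\le\nu$. By Proposition 6, the probability that $\operatorname{rk}_{\mathbb Q}Y-\operatorname{rk}_{\mathbb F_p}Y\ge\varepsilon N$ for some prime $p$ is at most
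$$k^{N/2}\sum_{m\ge0}\frac{(cM/n)^m}{m!}\Big(\frac{10}\varepsilon\Big)^m\Big(\frac NM\Big)^{\varepsilon N/6}=e^{O(N)}n^{-\varepsilon N/6}\to0.$$
The rank over a field depends only on its characteristic, so (a) follows. ∎

### Part (b)

Fix $c'$ with $\limsup c<c'<c_d^*$. Obtain $Y$ from $Y'=Y_d(n,c'/n)$ by keeping each facet independently with probability $c/c'$.

Two distinct simplex boundaries that share a facet have $d+3$ vertices and $2d+3$ facets in total. By the first moment method, the simplex boundaries in $Y'$ are a.a.s. facet-disjoint, and there are at most $\log n$ of them. Condition on a complex $Y'$ satisfying this, (F1), (F3) and part (a). Then $\beta_p:=\dim H_d(Y';\mathbb F_p)$ is $o(N)$ uniformly in $p$.

A *circuit* is a minimal linearly dependent set of facets. We show that a.a.s. every circuit of $Y$, over $\mathbb Q$ and over every $\mathbb F_p$, is a simplex boundary. Let $\Pi$ be the set of primes dividing the order of the torsion of $H_{d-1}(Y';\mathbb Z)$. Then $|\Pi|=O(N)$.

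Over $\mathbb Q$, the disjoint simplex boundaries form a basis of the cycle space of $Y'$. By comparing dimensions, the same holds over $\mathbb F_p$ for $p\notin\Pi$. In these cases they are the only circuits.

Let $p\in\Pi$. The cycles supported on a given circuit form a line in $H_d(Y';\mathbb F_p)$, and this line is cut out by the vanishing of some $\beta_p-1$ coordinates. Since $Y'$ has at most $N+\beta_p$ facets, it has at most $\binom{N+\beta_p}{\beta_p-1}=e^{o(N)}$ circuits. Every circuit is a core. By (F3) and minimality, it either is a simplex boundary or has more than $\delta n^d$ facets. The probability that some large circuit, for some $p\in\Pi$, survives in $Y$ is at most
$$O(N)\,e^{o(N)}(c/c')^{\delta n^d}\to0.$$

Cycles supported on circuits span the cycle space. So a.a.s., over every field, the simplex boundaries in $Y$ form a basis of $H_d(Y)$. In particular the rank does not depend on the field, and $H_{d-1}(Y;\mathbb Z)$ is torsion-free. ∎

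### Part (c)

We use a five-facet Möbius band. Mészáros [16] used the corresponding pentagon cocycle for two-dimensional determinantal hypertrees.

Take five vertices indexed by $\mathbb Z/5$, a list $\rho$ of $d-2$ further vertices, and one more vertex $v$. Define the oriented faces
$$\tau_i=[i,i+1,\rho],\qquad\sigma_i=[i,i+1,i+2,\rho]\qquad(i\in\mathbb Z/5).$$
Then $\partial\sum_i\sigma_i=2\sum_i\tau_i+w$, where the integer chain $w$ involves none of the $\tau_i$. Write $v*$ for the cone with apex $v$, and put $\zeta=\partial(v*\sum_i\tau_i)$. Every cycle not involving $v$ is the boundary of its cone, so
$$\partial\sum_i\sigma_i=2\zeta+\partial(v*w).\tag6$$

Let $Q$ be the set of facets occurring in $v*w$. None of them contains any $\tau_i$. Let $Y^-$ be obtained from $Y$ by deleting all facets that contain some $\tau_i$. Call this placement of the $d+4$ vertices *good* if:

1. the facets of $Y$ that contain some $\tau_i$ are exactly the five $\sigma_i$;
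2. $Q\subseteq\operatorname{cl}(Y^-)$.

For a good placement, (6) shows that $[\zeta]\in H_{d-1}(Y;\mathbb Z)$ has finite order. Each $\sigma_i$ contains exactly two of the $\tau_j$. So the indicator function of the five ridges $\tau_j$ is a mod $2$ cocycle of $Y$. Its value on $\zeta$ is $5\equiv1$, and hence $[\zeta]$ has even order. It remains to show that a good placement exists with probability bounded away from zero.

Fix $\sigma\in Q$. Let $F$ be the fraction of vertex permutations $\pi$ fixing $\sigma$ pointwise for which no facet of $Y$ contains any $\pi\tau_i$. Any $j$ distinct ridges are all uncovered with probability $e^{-jc}+o(1)$, for fixed $j$. Each $\tau_i$ has a vertex outside $\sigma$, so two independent choices of $\pi$ give ten distinct ridges with probability $1-o(1)$. Thus $\mathbb EF\to e^{-5c}$ and $\mathbb EF^2\to e^{-10c}$, and so $F/\mathbb EF\to1$ in $L^2$.

The law of $Y^-$ is that of $Y$ conditioned on all the $\tau_i$ being uncovered. By symmetry,
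$$\Pr\big(\sigma\in\operatorname{cl}(Y^-)\big)=\frac{\mathbb E\big[F\,\mathbf 1_{\sigma\in\operatorname{cl}(Y)}\big]}{\mathbb EF}=\Pr\big(\sigma\in\operatorname{cl}(Y)\big)+o(1).$$
By (F2), this is bounded away from zero. The events $\sigma\in\operatorname{cl}(Y^-)$ are increasing and $|Q|$ is bounded. By Harris's inequality, condition 2 has probability bounded away from zero. Condition 1 is independent of condition 2 and has probability $\Theta(n^{-5})$.

The number $X$ of good placements therefore satisfies $\mathbb EX=\Omega(n^{d-1})$. Any $j$ of the five facets $\sigma_i$ span at least $j$ vertices. So the pairs of placements sharing exactly $j$ of these facets contribute
$$O\big(n^{2(d+4)-j}\,n^{-(10-j)}\big)=O(n^{2d-2})$$
to $\mathbb EX^2$. Hence $\Pr(X>0)\ge(\mathbb EX)^2/\mathbb EX^2=\Omega(1)$. ∎

## 8. Open questions

We have not determined the growth constants of the $\mathbb Z$-acyclic hypertrees or of the collapsible ones, nor the typical order of the torsion of a uniformly random hypertree. Theorem 4 does not address odd torsion above $c_d^*$, or the range $c\to\infty$ of the Łuczak–Peled conjecture.
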